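\documentclass{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\bu{\mathbf{u}}\def\bv{\mathbf{v}}\def\bp{\mathbf{p}}\def\bw{\mathbf{w}}
\def\bff{\mathbf{f}}\def\ba{\mathbf{a}}\def\bn{\mathbf{n}}
\def\cM{\mathcal{M}}\def\cP{\mathcal{P}}\def\cB{\mathcal{B}}

\title{Asymptotic enumeration of regular planar graphs\\ and of planar graphs with degrees at most five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Noy, Requil\'e and Ru\'e found the asymptotic number of labelled 4-regular planar graphs and left the 5-regular case open.
We extend their theorem to every set $\Omega$ of positive integers whose largest element is 3, 4 or 5.
The number of labelled planar graphs with $n$ vertices and all degrees in $\Omega$ is asymptotically $g\cdot n^{-7/2}\gamma^n n!$, where $n$ is taken even if all the degrees are odd.
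The number of unlabelled ones is asymptotically $\tilde g\cdot n^{-7/2}\tilde\gamma^{\,n}$.
This covers regular planar graphs of every degree greater than two.
The proof uses no computer algebra: it combines the solution of a loop model with signed weights and a convexity argument.
\end{abstract}

\section{Introduction and statement of results}

Building on the decomposition in \cite{NRR19}, Noy, Requil\'e and Ru\'e \cite{NRR2} proved that the number of labelled 4-regular planar graphs on $n$ vertices satisfies
\begin{equation}\label{eq:main}
g_n\sim g\cdot n^{-7/2}\gamma^n n!,
\end{equation}
with $\gamma\approx4.10228$.
They list the 5-regular case among the open problems in the area.
It is the last one, since a planar graph has a vertex of degree at most five.
Here we prove \eqref{eq:main} for any set of allowed degrees with maximum 3, 4 or 5, together with its analogue for unlabelled graphs.

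Estimates of the form \eqref{eq:main} were first obtained for 2-connected planar graphs \cite{BGW02}, for all planar graphs \cite{GN09} and for cubic planar graphs \cite{BKLM07,NRR20}.
For 5-regular planar graphs there is a recursive generation \cite{HMR11}, but we know of no asymptotic formula.
In the unlabelled setting, Stufler \cite{S26} recently solved the cubic case, using computed bounds and local large deviation theorems.

The labelled results above start from explicit equations for 3-connected maps.
One then checks numerically that the dominant singularity comes from these maps, and computes its type.
For degree four this already requires very large polynomials.
For degree five there is a further obstacle: double edges can form long cycles, so that removing them by inclusion--exclusion leads to a model of maps decorated by loops.

We proceed in three steps.
First we choose signed weights on arbitrary maps so that their 3-connected components carry the same weights as those of our graphs, in the spirit of the counterterms of \cite{BIPZ78}.
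These maps obey the equation of the $O(n)$ loop model with $n=1$ \cite{K89,BBG12}, which we solve by a rational parametrisation.
(The related Ising model was used in \cite{NRRbip} to count 3-connected bipartite maps.)
Next we show that the signs cancel in the series we need, and deduce that the singularity comes from the 3-connected components.
Finally we determine its type from the logarithmic convexity of series with non-negative coefficients.
Positivity is exploited for a similar purpose, in a different way, in \cite{DNY22,CC25}.

Fix a set $\Omega$ of positive integers with $d=\max\Omega\in\{3,4,5\}$.
An \emph{$\Omega$-graph} is a simple planar graph with all its degrees in $\Omega$.
If all the elements of $\Omega$ are odd, then $n\to\infty$ through even values.
All constants depend on $\Omega$.

\begin{theorem}\label{thm:main}
(a) There are $c,\gamma>0$ such that the number $c_n$ of connected labelled $\Omega$-graphs with $n$ vertices satisfies
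\[
c_n\sim c\cdot n^{-7/2}\cdot\gamma^n\cdot n!.
\]
The derivative of $C(x)=\sum c_nx^n/n!$ is an algebraic function over $\mathbb Q(x)$, and $\gamma$ is an algebraic number.

(b) The number $g_n$ of labelled $\Omega$-graphs with $n$ vertices satisfies
\[
g_n\sim g\cdot n^{-7/2}\cdot\gamma^n\cdot n!,\qquad\text{where } g=c\,e^{C(1/\gamma)}.
\]
\end{theorem}

The case $\Omega=\{4\}$ is the main theorem of \cite{NRR2}, apart from the explicit constants.
The case $\Omega=\{5\}$ solves the problem mentioned above.
Our second result counts the same graphs up to isomorphism; for $\Omega=\{3\}$ it is due to Stufler \cite{S26}.

\begin{theorem}\label{thm:unl}
There are $\tilde c,\tilde g>0$ and $\tilde\gamma>1$ such that the numbers of connected and of arbitrary unlabelled $\Omega$-graphs with $n$ vertices satisfy
\[
\tilde c_n\sim\tilde c\cdot n^{-7/2}\cdot\tilde\gamma^{\,n},\qquad
\tilde g_n\sim\tilde g\cdot n^{-7/2}\cdot\tilde\gamma^{\,n}.
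\]
\end{theorem}

\paragraph{Remark.}
We do not compute the constants numerically.
We also do not treat irregular graphs with $d\ge6$, for which the reduction in Section \ref{sec:loop} breaks down.

\medskip

Section \ref{sec:prelim} fixes the conventions.
Sections \ref{sec:graphs} and \ref{sec:maps} give the equations for graphs and for weighted maps, and Section \ref{sec:solve} solves the latter.
The theorems are proved in Section \ref{sec:asymptotic}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Planar graphs, maps and networks}

Graphs are simple and, until the proof of Theorem \ref{thm:unl}, labelled.
Maps are unlabelled, lie on the sphere, and may have loops and multiple edges.
A \emph{network} is a planar graph or map with two ordered vertices, the \emph{poles}, which becomes nonseparable and stays planar when a root edge is added between them.

We use Tutte's decomposition \cite{T66} (see also \cite{BGW02,CFKS08}).
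A network is of exactly one of four kinds: a single edge, a series composition, a parallel composition, or an \emph{h-network}.
The last is obtained from a unique 3-connected \emph{core} by deleting the root edge and substituting networks for the other edges.
By Whitney's theorem a labelled core has exactly two embeddings.

\subsection{Generating functions}

Inequalities between power series are coefficientwise.
We write $f\succeq f_1$ if $f\ge\varepsilon x^kf_1$ for some $\varepsilon>0$ and $k\ge0$.
For positive functions, $f\asymp f_1$ means that $f/f_1$ is bounded above and below by positive constants.
We use Pringsheim's theorem in this form: a series with non-negative coefficients that continues analytically along $[0,x_1)$ converges there.

Series in $r,s$ are taken modulo $r^d$ and $s^d$, and $\sum_{a,b\ge1}y_{ab}r^as^b$ is identified with the matrix $(y_{ab})$.
Products involving the matrix $J$ defined below are matrix products.

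We call $\Omega\subseteq\{2,4\}$ the \emph{even case}.
In that case we set to zero all the variables $v_j,\ell_j,N_j$ with $j$ odd and $y_{ab},e_{ab}$ with $a+b$ odd, and work only with the others.

\section{Equations for planar graphs}\label{sec:graphs}

A \emph{rooted graph} is a connected planar graph with an unlabelled root vertex, all the other vertices having degree in $\Omega$.
Let $D(r)=\sum_{k\le d}D_k(x)r^k$ be their exponential generating function, where $r$ marks the degree of the root.
The ways of completing a vertex of degree $j$ by attaching a rooted graph are counted by
\begin{equation}\label{eq:v}
v_j=x\sum_{k\in\Omega,\ k\ge j}D_{k-j}.
\end{equation}
Thus $v_0=C^\bullet(x):=xC'(x)$, $v_d=x$, and $v_j=0$ for $j>d$.
Put $\bv=(v_1,\dots,v_d)$ and $J=(v_{a+b})_{1\le a,b<d}$, and let $\langle\cdot\rangle$ be the linear map $s^j\mapsto v_j$.

Let $Y=\sum y_{ab}r^as^b$ count networks whose poles are unlabelled and have degrees $a,b$, and whose other vertices are completed in this way.
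Let $S$, $Q$ and $T$ count the series networks, the non-series networks and the h-networks among them.

We define the series $H(Y,\bv)$ as a sum over 3-connected maps rooted at a directed edge.
We delete the root edge and give each remaining half-edge a \emph{label} in $\{1,\dots,d-1\}$.
An edge with labels $a,b$ has weight $y_{ab}$.
A vertex with label sum $j$ has weight $v_j$, except for the poles, which have weights $r^j$ and $s^j$.
The decomposition of networks gives
\begin{equation}\label{sys:graph}
\begin{gathered}
T=\tfrac12H(Y,\bv),\qquad E=\exp(S+T),\qquad Q=(1+rs)E-1-S,\\
S=QJY,\qquad Y=Q+S,\qquad rD'(r)=D(r)\langle rsE\rangle.
\end{gathered}
\end{equation}
The last equation, valid modulo $r^{d+1}$, is obtained by marking an edge at the root.

Let $\bp=(Y,\bv)$, and let $\bu$ be the vector of non-zero entries of $(Y,S,T,\bv)$.
Then \eqref{eq:v} and \eqref{sys:graph} form a system $\bu=\bff(x,\bu)$ with non-negative coefficients, which is polynomial except for $H$.
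Let $\rho$ be the radius of convergence of $y_{11}$.
It is positive, since there are at most exponentially many unlabelled planar graphs with $n$ vertices.

\begin{lemma}\label{lem:compare}
Every entry of $\bp$ is a non-constant series.
We have $y_{11}\succeq u$ for each entry $u$ of $\bu$, while $y_{ab}\succeq y_{11}$ and $C^\bullet\succeq y_{11}$.
Moreover $\rho$ and $\bu(\rho)$ are finite.
If $|x|=\rho$ and $x\ne\rho$ (and $x\neq-\rho$ when all degrees are odd), then $|y_{ab}(x)|<y_{ab}(\rho)$.
\end{lemma}

\begin{proof}
Cutting an edge of the tetrahedron, octahedron or icosahedron gives a network $\mathcal N$ counted by $S_{11}$.
Parallel copies of $\mathcal N$ give $Q_{aa}\ne0$ for $a\geq 2$, and identifying its poles gives $D_{2k}\neq0$.
If $\Omega$ contains an odd $k$, then $D_1=v_1\ge xD_{k-1}\ne0$, so all $D_j$ and $v_j$ with $j\le d$ are non-zero.
In that case the inequality $y_{ab}\ge S_{ab}\ge Q_{aa}v_{a+c}y_{cb}$ and the equation for $D$ give
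\[
S_{ab}\succeq y_{1b}\succeq y_{11},\qquad y_{11}\succeq v_{b+1}y_{1b},\qquad y_{1b}\succeq y_{ab},\qquad
v_j\succeq v_1\succeq D_{d-1}\succeq S_{d-2,1}\quad(0\le j<d).
\]
In the even case the first three relations hold for odd $a,b$.
We add $y_{33}\succeq S_{22}\succeq y_{22}\succeq S_{11}$ and $v_0,v_2\succeq D_2\succeq S_{11}$.
As $T\le Y$, the first claims follow.

From $y_{11}\ge1+v_2y_{11}$ we get $v_2<1$ on $(0,\rho)$.
Since $v_2\succeq y_{11}$, both $\rho$ and $\bu(\rho)$ are finite.

Finally, $y_{11}(0)=1$, and there are 2-connected $d$-regular planar graphs of orders $4,6$ for $d=3$, of orders $8,9$ for $d=4$, and of orders $16,18$ for $d=5$.
(For $d=4,5$ take the medial graphs and the snubs of the square pyramid and the triangular prism.)
If $d$ is odd and $\Omega$ contains an even $k$, attaching $(k-2)/2$ copies of $\mathcal N$ by both poles to the middle of a path of length two gives a network of odd order.
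So $y_{11}$ has period 2 if all degrees are odd, and period 1 otherwise.
The last claim follows from $y_{ab}\succeq y_{11}$.
\end{proof}

In particular $H$ converges at $\bp(\rho)$, and is analytic at $\bp(x)$ for $x<\rho$.
From now on we write $y=y_{11}$ and
\[
L=\frac{Y^2}{1+Y}+H(Y,\bv).
\]

\begin{lemma}\label{lem:ineq}
The following hold for $0<x\le\rho$.

(a) The first row of $Q$ is $(1,0,\dots,0)$, and $1\le L_{22}-Q_{22}\le1+Q_{22}$.

(b) $y_{ab}\ge y_{a1}y_{1b}/y$.

(c) If $d=5$ then $\kappa:=v_4y^2+4v_5y\,y_{12}<1$. If $d=4$ then $v_4(1+Q_{22})<1$.
\end{lemma}

\begin{proof}
(a) A non-series network with a pole of degree one is an edge.
Also $L_{22}=y^2+H_{22}=2Q_{22}+1$.

(b) Write a network as a series composition of non-series factors.
If some factor is a single edge, cut before the first such factor and after the last one.
These networks contribute $\sigma_ay\sigma_b$ to $y_{ab}$, for certain $\sigma_a$ with $\sigma_1=1$.
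When $b=1$ there are no others.

(c) Let $d=5$, and take a rooted 3-connected 4-regular map with $m$ vertices.
Use only label 1 at the poles, and at each other vertex use label 1 with at most one label 2.
By (b) this contributes at least $y^3\kappa^{m-2}$ to $H_{33}$.
There are infinitely many such maps and $H_{33}$ is finite, so $\kappa<1$.

If $d=4$, we instead split any set of non-pole vertices, each into two vertices of degree three joined by an edge labelled $2,2$.
This preserves 3-connectivity, and gives $v_4(1+v_4y_{22})y^2<1$.
Since $y\ge1$ and $y_{22}\ge Q_{22}(1+v_4y_{22})$, we obtain $v_4Q_{22}\le1-(1+v_4y_{22})^{-1}<1-v_4$.
\end{proof}

\begin{lemma}\label{lem:system}
Suppose that $y'(x)$ is bounded on $(0,\rho)$.
Then $\bu'$ and $\nabla H(\bp(x))$ are bounded, and the Jacobian matrix $\bff_\bu$ has spectral radius less than one at $x=\rho$.
As $x\to\rho$ we have $\bu''=O(1+\|\nabla^2H\|)$ and $(C^\bullet)''\asymp1+\|\nabla^2H\|$.
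\end{lemma}

\begin{proof}
By Lemma \ref{lem:compare}, $\bu'(\rho)$ is finite and has positive entries.
So $T'\ge\frac12\nabla H\cdot\bp'$ bounds $\nabla H$.
The matrix $\bff_\bu$ is nilpotent at $x=0$, hence $\bu'=\sum_k\bff_\bu^k\bff_x$ as formal series, and by positivity also at $\rho$.
The tails $\bff_\bu^k\bu'$ of this sum tend to zero, which bounds the spectral radius.
Differentiating the system twice gives the upper bounds.
The lower bound follows from $C^\bullet\succeq T_{ab}$ and $T''\ge\frac12\nabla^2H(\bp',\bp')$.
\end{proof}

\section{Equations for weighted maps}\label{sec:maps}

\subsection{Diagrams}

A \emph{diagram} is a map which may also have \emph{legs} (dangling half-edges), with a label in $\{1,\dots,d-1\}$ on each half-edge.
A leg with label $a$ has weight $\ell_a$, an edge with labels $a,b$ has weight $e_{ab}=e_{ba}$, and a vertex with label sum $j$ has weight $v_j$.
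We regard $\theta=(\ell,e,\bv)$ as a vector of independent variables, and write $\ell(r)=\sum\ell_ar^a$ and $e(r,s)=\sum e_{ab}r^as^b$.

Let $\tau(X_{a_1}\cdots X_{a_k})$ count diagrams rooted at a corner, in which the root vertex has weight 1 and its half-edges have labels $a_1,\dots,a_k$ in this order.
We extend $\tau$ linearly to polynomials in the non-commuting letters $X_a$.
With $X(r)=\sum X_ar^a$, put
\[
N(r)=\tau\Big(\frac1{1-X(r)}\Big),\qquad
\widehat Y=\tau\Big(\frac1{1-X(r)}\,\frac1{1-X(s)}\Big),\qquad \Gamma=N(r)N(s).
\]
Splitting the root vertex, we see that $\widehat Y$ counts diagrams with an extra directed edge between two distinct vertices.
Consider the block of this edge, and assign to each of its half-edges the diagram lying in the following corner.
Then $\widehat Y=\Gamma(1+Y)$, where $Y$ now counts map networks with edge weight $\Gamma e$.
Among these, the non-series networks are counted by $Y(I+JY)^{-1}$ and the parallel ones by $Y^2/(1+Y)$.
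Hence
\begin{equation}\label{sys:map}
\Gamma e=Y(I+JY)^{-1}-L,\qquad
N=1+\ell(r)N+e(r,r)N^2+\langle e\widehat Y\rangle .
\end{equation}
The second equation follows the first half-edge after the root corner.
These equations determine $N$ and $Y$ as formal series in $\bv$.
Conversely, they give $\theta=\Psi(N,Y,\bv)$ explicitly in terms of $H$.

We now insert the graph series of Section \ref{sec:graphs} and define
\[
\theta(x)=\Psi(1,\bp(x)).
\]
At $\theta(x)$ the diagram series are therefore $N=1$ and $Y=Y(x)$, and $e=Q-L$.
Since $(I+JY)^{-1}=I-JQ$, the function $\theta(x)$ is analytic on $[0,\rho)$ and continuous at $\rho$.
By Lemma \ref{lem:ineq}(a), the first row of $e$ is $(1,0,\dots,0)$ and
\begin{equation}\label{eq:e22}
-1-Q_{22}\le e_{22}\le-1 .
\end{equation}

\subsection{Skeletons}

Although $\theta(x)$ has negative entries, the series we need have non-negative coefficients.
To see this we adapt the reduction of quadrangulations in \cite{MS68}, working in a universal cover as in \cite{B22}.

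Consider diagrams with a fixed positive number of unlabelled \emph{special} edges, one of them directed.
The vertices incident with special edges have label sums less than $d$.
They receive any weight that depends only on these sums and on the arrangement of the special edges.

The radial map of a diagram has a vertex for each vertex and each face, and an edge for each corner.
It is bipartite, with a face of degree four for each edge and one of degree two for each leg.
Puncture the faces of the special edges, and lift the radial map to the universal cover of the punctured sphere, which is a plane.
A \emph{$k$-disc} is a closed disc bounded by a cycle of length $k$ in the lift.
A \emph{skeleton} is a diagram with no 2-discs in which every 4-disc is a face.

\begin{lemma}\label{lem:skeleton}
At $\theta=\theta(x)$, the total weight of these diagrams equals the total weight of the skeletons among them, when $e_{ab}$ is replaced by $y_{ab}(x)$.
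\end{lemma}

\begin{proof}
Up to deck transformations there are finitely many 2-discs and 4-discs, so each lies in a maximal one.
A non-trivial deck transformation fixes no disc.

Two 2-discs sharing an edge or an interior point lie in a common 2-disc.
So the maximal ones project to non-overlapping pieces, each of which we collapse to an edge.
The lift becomes simple.
The inverse operation inserts an arbitrary corner-rooted diagram in each corner, which contributes a factor $N=1$.

Now suppose that two 4-discs overlap and neither contains the other.
As the lift is simple and bipartite, the boundary of one consists of a path of length two inside the other and a path of length two outside it.
Their union is then a 4-disc.
So the maximal 4-discs project to a partition of the unpunctured faces, and emptying them leaves a skeleton.
The content of each is a simple quadrangulation of a quadrangle, that is, a network.

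Conversely, fill the faces of a skeleton with arbitrary networks.
No 2-disc is created.
Suppose a 4-cycle enters one of the filled faces without being contained in it.
Then it crosses the face by a path of length two between opposite vertices, and these vertices are joined in the skeleton by a third path of length two, besides the two bounding the face.
Two of the three paths bound a 4-disc that is not a face, which is impossible.
Hence the decomposition is bijective.
\end{proof}

\begin{lemma}\label{lem:positive}
At $\theta=\theta(x)$ we have, as series in $x$:

(a) $\partial_{v_1}\tau(X_1^k)\ge0$ for all $k$, and $\partial_{v_1}\tau(X_1)\ge y$;

(b) $\partial_{e_{11}}\widehat y_{11}$ is at least the series of networks counted by $y$ with a marked edge, and hence at least $xy'(x)$.
\end{lemma}

\begin{proof}
(a) Replace the root vertex by a star of $k$ special edges whose leaves have label sum one.
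Attach a pendant special edge to the marked vertex, and apply Lemma \ref{lem:skeleton}.
For $k=1$ there is a skeleton with a single ordinary edge.

(b) Make the extra edge of $\widehat Y$ and the marked edge special.
Given a graph network with a marked edge, embed it together with its root edge, use label 1 throughout, and apply the reduction above.
This presents it as a skeleton whose ordinary edges are replaced by networks and whose non-pole vertices are completed by rooted graphs.
If we forget the embeddings of these pieces, their choices are counted by the weight of the skeleton.
\end{proof}

\section{Counting diagrams}\label{sec:solve}

\subsection{Reduction to a loop model}\label{sec:loop}

Let $\cP$ be the set of real $\theta$ with $e_{11}>0$, $v_d>0$ and $e_{11}e_{22}<e_{12}^2$.
It contains $\theta(x)$ for $0<x\le\rho$.
Write $e=e_{11}\eta(r)\eta(s)+e'$ with $\eta(r)=r+\cdots$, so that $e'$ involves only labels at least two and $e'_{22}<0$.
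Accordingly, we let each edge be either \emph{light} (first term) or \emph{heavy} (second term).
Since $d\le5$, no vertex has three heavy half-edges.
So the components formed by the heavy edges are single vertices, paths and cycles.

Let $\lambda$ mark light half-edges, and put $R_\lambda=(1-\ell(s)-\lambda\eta(s))^{-1}$.
For $a,b\ge2$ define
\[
B_a=\langle s^aR_\lambda\rangle,\qquad K_{ab}(\lambda,\lambda')=\langle s^{a+b}R_\lambda R_{\lambda'}\rangle,\qquad
G=e'(I-K(\lambda,\lambda)e')^{-1}.
\]
The three kinds of components are counted by
\[
V_1=\langle\log R_\lambda\rangle,\qquad V_2=\tfrac12B^{\mathsf T}GB,\qquad
V_3=-\tfrac12\log\det(I-K(\lambda,\lambda')e'),
\]
where $\lambda$ and $\lambda'$ refer to the two sides of a cycle.
Set
\[
t=1/v_d,\qquad U=t\Big(\frac{\lambda^2}{2e_{11}}-V_1-V_2\Big).
\]

If $d\le4$, then $K$ is constant.
We put $z=\lambda$, and $U=\sum_{k\le d}U_kz^k$ is a polynomial with
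\begin{equation}\label{eq:top}
U_3=-\frac13\quad(d=3),\qquad U_4=-\frac14\cdot\frac{1+v_4e'_{22}}{1-v_4e'_{22}}\quad(d=4).
\end{equation}

If $d=5$, the non-zero entries of $K$ are $K_{23}=K_{32}=v_5$ and $K_{22}=v_4+v_5(2\ell_1+\lambda+\lambda')$.
Hence $\det(I-Ke')=-v_5e'_{22}(z+z')$, where $z=\lambda-\lambda_0$ and $z'=\lambda'-\lambda_0$ for some $\lambda_0(\theta)$.
We find $G_{22}=-1/(2v_5z)$ and $\partial_\lambda G_{ab}=2v_5G_{a2}G_{2b}$.
It follows that $G=G^0-\bn\bn^{\mathsf T}/(2v_5z)$, where $G^0$ and $\bn$ do not depend on $\lambda$, $n_2=1$ and $G^0_{2b}=0$.
The polynomial $\bn\cdot B$ is cubic with leading coefficient $v_5$.
With $h=\bn\cdot B(\lambda_0)/(2v_5)$ we obtain
\begin{equation}\label{eq:U}
U=\sum_{k=0}^5U_kz^k+\frac{h^2}z,\qquad U_5=\frac1{20},\qquad
(GB)_2=-\frac{z^2}2+(\text{affine in }z)-\frac hz .
\end{equation}
All the coefficients are rational in $\theta$, without poles on $\cP$.

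We can vary each of $t,U_1,U_2,h$ separately while fixing the others and $U_3,\dots,U_d$.
Indeed, multiplying $e$ and dividing $\bv$ by the same factor changes only $t$, and $v_1$ changes only $U_1$.
The variable $e_{11}$, with $\eta$ and $e'$ fixed, adds a multiple of $\lambda^2$ to $U$.
For $d=5$, the variable $v_2$ changes only $U_1,U_2,h$, and $\partial h/\partial v_2=1/(2v_5)$.
(We ignore $U_0$ here. In the even case $U$ is even, and only $t$ and $U_2$ are varied.)

Let $\mu(\lambda^k)/t$ count the corner-rooted diagrams whose root vertex has $k$ light half-edges and nothing else, with no weight on this vertex or its labels.
Extend $\mu$ linearly, and let $W=\sum_k\mu(\lambda^k)\lambda^{-k-1}$, seen as a function of $z$.
The first edge at the root is either a loop or leads to a heavy component.
In the second case we merge the root with that component or, for a cycle, with the side facing it.
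This gives the Tutte equation
\begin{equation}\label{eq:tutte}
\mu(\lambda^{k-1}\Phi)=\sum_{i+j=k-2}\mu(\lambda^i)\mu(\lambda^j),\qquad \Phi=U'(z)-W(-z),\qquad k\ge1.
\end{equation}
Here and below the term $W(-z)$ is absent if $d\le4$.
Put $M_k=\mu(z^k)$ and, if $d=5$, $M_*=h\,\mu(1/z)$.

\begin{lemma}\label{lem:moments}
The coefficients of $N$ and $Y$ are polynomials in $M_1,\dots,M_d,M_*$, with coefficients that are rational in $\theta$ and have no poles on $\cP$.
\end{lemma}

\begin{proof}
Let $F$ count unrooted diagrams, each divided by its number of automorphisms, and let $\partial$ be a derivative in $\theta$.
Marking a heavy component or a light edge gives
\[
\partial F=-t^{-1}\mu\big(\partial(U/t)\big)+t^{-2}(\mu\otimes\mu)(\partial V_3)-\partial e_{11}/(2e_{11}),
\]
where the derivatives are at fixed $\lambda,\lambda'$.
If $d\le4$, then $\partial V_3$ is constant.
If $d=5$, it is a constant plus $\partial\lambda_0/(z+z')$, and \eqref{eq:tutte} with $k=1$ gives $(\mu\otimes\mu)(1/(z+z'))=-\mu(U')$.
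This term converts the derivative of $U/t$ at fixed $\lambda$ into its derivative at fixed $z$.
So $\partial F$ is an affine function of the $M_k$ and $M_*$.

On the other hand $\partial F/\partial\ell_a=\langle s^aN(s)\rangle$.
Similarly $\partial F/\partial e_{ab}$ is, up to a factor $\frac12$ when $a=b$, equal to $\langle s^{a+b}N(s)^2\rangle$ plus the image of $r^as^b\widehat Y$ under $\langle\cdot\rangle$ in both variables.
Since $v_d\neq0$, these equations are triangular in the coefficients of $N$ and $\widehat Y$.
\end{proof}

\subsection{The rational parametrisation}

Let $x>0$ be small and let $\theta$ be real and close to $\theta(x)$.
The number of diagrams is at most exponential in the number of half-edges.
So the series above converge, and $W$ is holomorphic outside a disc $|\lambda|\le R_0$ independent of $x$.
As $x\to0$, we have $\Phi/t\to\lambda$ on any fixed larger disc, and $\lambda_0\to-\infty$ if $d=5$.
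By \eqref{eq:tutte}, $\Phi W-W^2$ extends holomorphically to that disc, where it is close to $t^2$.
Thus $(\Phi-2W)^2$ is holomorphic and close to $t^2(\lambda^2-4)$.
It has exactly two zeros $z_-<z_+$, which are simple and analytic in $\theta$, and positive if $d=5$.
Therefore $W$ is holomorphic and bounded off $[z_-,z_+]$, and
\begin{equation}\label{eq:RH}
W(z+i0)+W(z-i0)+W(-z)=U'(z)\quad(z_-<z<z_+),\qquad W=t/z+O(z^{-2}).
\end{equation}
A derivative $\partial W$ in $\theta$, at fixed $z$, satisfies \eqref{eq:RH} with $\partial t,\partial U$ in place of $t,U$.
It has at most inverse square-root singularities at $z_\pm$.

Define
\[
z(\omega)=\omega+\alpha+\frac\beta\omega\quad(d\le4),\qquad
z(\omega)=\frac\beta4\Big(\omega-\frac1\omega\Big)+\alpha\,\frac{\omega+1}{\omega-1}\quad(d=5).
\]
In the first case we choose $\alpha$ and $\beta>0$ with $z_\pm=\alpha\pm2\sqrt\beta$; in the even case $\alpha=0$.

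In the second case let $\alpha>\beta>0$ and $\delta=\alpha-\beta$.
Then $z(1/\omega)=-z(\omega)$, $z(-1)=0$ and $z'(-1)=-\delta/2$.
The function $z$ has a minimum greater than $\alpha$ on $(1,\infty)$, and a maximum in $(0,\alpha)$ on $(-\infty,-1)$.
Their ratio goes from 1 to 0 as $\beta/\alpha$ goes from 0 to 1, so we can choose them to be $z_+$ and $z_-$.
The four critical values are then $\pm z_\pm$.
The $\omega$-sphere consists of three sheets, containing $\infty$, $\pm1$ and $0$ respectively.
The first two are joined along $[z_-,z_+]$, and the last two along $[-z_+,-z_-]$.

By \eqref{eq:RH}, for $d=5$ the functions
\[
W(z),\qquad U'(z)-W(z)-W(-z),\qquad U'(z)-U'(-z)+W(-z)
\]
on the three sheets form one rational function $f(\omega)$.
Comparing poles we get
\begin{equation}\label{eq:W}
f\,dz=t\,\frac{d\omega}\omega+d\Pi,\qquad \Pi=\Pi_1+\Pi_0-\frac{2h^2}{\delta(\omega+1)},
\end{equation}
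where $\Pi_1$ is the principal part of $U(z)$ at $\omega=1$, and $\Pi_0$ is that of $U(z)+U(-z)$ at $\omega=0$, with the term $h^2/z$ omitted from $U$.
For $d\le4$ there are two sheets, carrying $W$ and $U'-W$, and $\Pi$ is the principal part of $U(z)$ at $0$.
An inverse square-root singularity of $f$ gives no pole of $f\,dz$.
So \eqref{eq:W} also gives $\partial W$, on replacing $t,U_k,h^2$ by their derivatives.

Let $Z_k$ be the constant term in the expansion of $z(\omega)^k$ at infinity.
It is a polynomial in $\alpha,\beta$, and $Z_1=\alpha$.
For $d\le4$ we have $Z_2=\alpha^2+2\beta$, $Z_3=\alpha^3+6\alpha\beta$ and $Z_4=\alpha^4+12\alpha^2\beta+6\beta^2$.
For $d=5$ it is homogeneous of degree $k$, and
\[
Z_2=\alpha^2+\alpha\beta-\beta^2/8,\qquad Z_5=\alpha^5+10\alpha^4\beta+10\alpha^3\beta^2 .
\]
Integrating $z^k$ against \eqref{eq:W} on a large circle gives
\begin{equation}\label{eq:ab}
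\partial M_k/\partial t=Z_k,\qquad\text{and}\qquad\partial M_1/\partial U_1=-\alpha\beta/2\quad\text{if } d=5.
\end{equation}
In particular $\alpha$ and $\beta$ are analytic in $\theta$.

The function $f$ itself has no poles at the critical points of $z$.
Let $\partial$ now be $\partial_\alpha$ or $\partial_\beta$ at fixed $\omega$, and sum the residues of $f\,\partial z\,d\omega/\omega$.
For $d=5$ the terms $W(\pm z)$ contribute $-t\,\partial\beta/\beta$ at each of $0$ and $\infty$.
The term $U_kz^k$ contributes $2U_k\partial Z_k$, because $z(1/\omega)=-z(\omega)$.
The term $h^2/z$ contributes $2\partial(h^2/\delta)$ at $-1$.
For $d\le4$ the only residue is $\sum U_k\partial Z_k-t\,\partial\beta/\beta$, at $0$.

Thus, with $\nu=h/\delta$, the point $\bw=(\alpha,\beta,\nu)$ is a critical point of
\begin{equation}\label{eq:Xi}
\Xi(\bw,\theta)=t\log\beta-\sum_{k=1}^dU_kZ_k-2h\nu+\delta\nu^2 .
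\end{equation}
For $d\le4$ we omit $\nu$ and the last two terms, and in the even case also $\alpha$.
This is an analogue of the functional of Mhaskar and Saff \cite{MS85}.
The variable $\nu$ will allow $\delta$ to pass through zero.

The equations $\nabla_\bw\Xi=0$ can be solved for $U_1,t,h$.
So their solutions with $\beta>0$ and $\theta\in\cP$ form an analytic manifold, on which $\bw$ is part of a system of local coordinates.
Let $\cM$ be its component containing the points just constructed.
Let $A=\nabla^2_\bw\Xi$, and let $\cM^\circ\subseteq\cM$ be the set where $A$ is invertible.
For small $x$ our point $q(x)$ above $\theta(x)$ lies in $\cM^\circ$, since $A\,d\bw=-\Xi_{\bw\theta}\,d\theta$ and $\Xi_{\bw\theta}$ is surjective.

\begin{lemma}\label{lem:manifold}
(a) The map $\pi=(N,Y,\bv)$ is rational in $(\bw,\theta)$ and analytic on $\cM$.
There is a matrix $\chi$, analytic on $\cM$, with $d\pi=\chi\,d\theta$.
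If $d=5$, then $M_*$ is $\nu$ times a function analytic on $\cM$.

(b) If $q\in\cM$ and $0\ne k\in\ker A(q)$, then the function $A(k,k)$ on $\cM$ has non-zero differential at $q$, provided that $\alpha>0$ and $\nu\neq0$ when $d=5$.
\end{lemma}

\begin{proof}
(a) By \eqref{eq:W}, $M_k$ is a polynomial in $\alpha,\beta,t,U_j$ and $h^2/\delta=\delta\nu^2$.
As $d(h^2)/\delta=2\nu\,dh$, the form $dM_k$ is a combination of $dt,dU_j,dh$ with polynomial coefficients.

Let $d=5$.
Near $\omega=-1$ we have $f=U'(z)-2W(0)+O(z)$, and $\mu(1/z)=-W(0)$.
Also
\[
\frac1{z(\omega)}+\frac2{\delta(\omega+1)}=\frac1\delta-\frac\beta{2\delta^2}(\omega+1)+\cdots .
\]
So \eqref{eq:W} gives $\delta\mu(1/z)=P-\beta h^2/(2\delta^2)$, where $P$ is linear in $t,U_1,\dots,U_5$ with coefficients polynomial in $\alpha,\beta$.
Thus $M_*=\nu(P-\beta\nu^2/2)$.
The same formula for $\partial W$ expresses $dM_*$ in terms of $dt,dU_j,dh$.
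All its coefficients are polynomial except that of $dh$, which is $P_1/\delta$ with $P_1=P-3\beta\nu^2/2$.

These identities extend to $\cM$.
There $dh=\nu\,d\delta+\delta\,d\nu$, and $dM_*$ is analytic, so $\nu P_1/\delta$ is analytic.
Since $\delta$ and $\nu$ are independent coordinates, $P_1/\delta$ is analytic too.
Now apply Lemma \ref{lem:moments}.

(b) Move on $\cM$ by varying $U_2$ or $\nu$ and adjusting $U_1,t,h$.
For $d\le4$, the derivative of $A(k,k)$ in $U_2$ is $-2k_\alpha^2-2k_\beta^2/\beta\ne0$.
For $d=5$ put $k_\delta=k_\alpha-k_\beta$.
The derivatives in $U_2$ and in $\nu$ are
\[
-2(k_\alpha+k_\beta/2)^2-\frac\delta\beta k_\beta^2
\qquad\text{and}\qquad
4k_\nu k_\delta-\frac{2\nu}\beta k_\beta^2 .
\]
Suppose that both vanish.
The last row of $Ak=0$ is $\nu k_\delta+\delta k_\nu=0$, so the second gives $2k_\delta^2+\delta k_\beta^2/\beta=0$.
Comparing with the first, either $k_\beta=0$ or $k_\alpha=k_\beta/4$.
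If $k_\beta\ne0$ we get $\alpha=-\beta/8$, which is excluded.
So $k_\beta=k_\alpha=0$, and the first row of $Ak=0$ gives $\nu k_\nu=0$.
Hence $k=0$, a contradiction.
\end{proof}

\section{Asymptotic enumeration}\label{sec:asymptotic}

Let $x_1\le\rho$ be maximal such that $q(x)$ continues analytically in $\cM^\circ$, above $\theta(x)$, for $0<x<x_1$.
By analytic continuation, $\pi(q(x))=(1,\bp(x))$, and $\Psi\circ\pi=\theta$ near $q(x)$.
The series in Lemma \ref{lem:positive} are given by functions analytic on $\cM$.
By Pringsheim's theorem they converge on $(0,x_1)$ and satisfy the stated inequalities there.
In the next three lemmas, all estimates are for $x\to x_1$.

\begin{lemma}\label{lem:compact}
The point $q(x)$ stays in a compact subset of $\cM$.
If $d=5$, then $\alpha$ is positive, and $\alpha$ and $\nu$ are bounded away from zero.
\end{lemma}

\begin{proof}
If $d=4$, then $U_4<0$ on $(0,\rho]$ by \eqref{eq:e22}, \eqref{eq:top} and Lemma \ref{lem:ineq}(c).
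So the equation $t/\beta=2U_2+6U_3\alpha+12U_4(\alpha^2+\beta)$ bounds $\alpha$, $\beta$ and $1/\beta$.
If $d=3$, use $U_1+2U_2\alpha=\alpha^2+2\beta$ and $t/\beta=2U_2-2\alpha$.

Let $d=5$.
As $\partial_{v_1}U'=-t$, formula \eqref{eq:W} gives
\[
\partial_{v_1}\tau(X_1^k)=\frac1{2\pi i}\oint(z+\lambda_0+\ell_1)^k\frac{2\alpha\,d\omega}{(\omega-1)^2}.
\]
For $k=1$ this is $\alpha\beta/2$, so $\alpha\beta\ge2$ by Lemma \ref{lem:positive}(a).
For $k=4$ it is $\alpha\beta/2$ times
\[
4\alpha^3+9\alpha^2\beta+\tfrac32\alpha\beta^2-\tfrac1{16}\beta^3+O((1+\alpha+\beta)^2).
\]
This is non-negative, so $\beta=O(1+\alpha)$.
The critical point equations give $t/\beta=\sum U_k(\partial_\alpha+\partial_\beta)Z_k$.
The left side is at most $t\alpha/2$, and the right side is at least $\frac34\alpha^4-O((1+\alpha)^3)$.
Hence $\alpha$ and $\beta$ are bounded above and below, and $\nu^2=\sum U_k\partial_\alpha Z_k$ is bounded.

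It remains to bound $|\nu|$ from below.
Since $N=1$, we have $\tau(X_1)=0$ and $\tau(X_2)=-\tau(X_1^2)=-y$.
Put
\[
m=\tau(X_1^3),\qquad X_*=2X_2+X_1^2,\qquad P_2=X_1^2-(m/y)X_1-y,
\]
so that $\tau(P_2)=\tau(X_1P_2)=0$.
We compute $\tau(X_*P_2)$ in two ways.

At $\theta(x)$ we have $\eta(r)=r$, so a half-edge with label 2 at the root is a leg or starts a heavy path.
We may therefore replace $X_1$ by $\lambda+\ell_1$, $X_2$ by $\ell_2+(GB)_2$, and $\tau$ by $\mu/t$.
By \eqref{eq:U}, $X_*$ becomes an affine function minus $2h/z$.
So $\tau(X_*P_2)=-2h\mu(P_2/z)/t=O(\nu)$, by Lemma \ref{lem:manifold}(a) and $h=\delta\nu$.

Next, following the first half-edge gives $\tau(X_aX_1)=(eJY)_{a1}=y_{a1}-(LJY)_{a1}$ for $a\ge2$.
Expanding the definitions of $\widehat y_{21}$ and $\widehat y_{31}$, we get $m=(LJY)_{21}$ and $\tau(X_*X_1^2)=(LJY)_{31}$.
Hence
\[
\tau(X_*P_2)=(LJY)_{31}-\frac{2y_{21}}y\,m+\frac{m^2}y+y^2 .
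\]
In a term of $[r^2](Y^2+H)$, the first pole has two half-edges with label 1.
Raising either label to 2 and using Lemma \ref{lem:ineq}(b) shows that $[r^3](Y^2+H)\ge(2y_{21}/y)[r^2](Y^2+H)$, for each power of $s$.
Also $[r^2]L=[r^2](Y^2+H)$ and $[r^3]L=[r^3](Y^2+H)-y^3s^3-3y^2y_{12}s^4$.
Since $(JY)_{31}=v_4y+v_5y_{12}$ and $(JY)_{41}=v_5y$, it follows that
\[
(LJY)_{31}\ge\frac{2y_{21}}y\,m-y^2\kappa .
\]
Therefore $\tau(X_*P_2)\ge y^2(1-\kappa)\ge1-\kappa(\rho)>0$, by Lemma \ref{lem:ineq}(c).
\end{proof}

\begin{lemma}\label{lem:critical}
We have $x_1=\rho$, and the conclusions of Lemma \ref{lem:system} hold.
The point $q(x)$ tends to some $q_1\in\cM\setminus\cM^\circ$ at which $\chi$ is invertible.
Moreover $\Lambda:=\|A^{-1}\|\asymp\|\nabla^2H\|$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:manifold}(a) and \ref{lem:compact}, $\chi$ is bounded.
So $y'$ is bounded on $(0,x_1)$ by Lemma \ref{lem:positive}(b), and Lemma \ref{lem:system} applies if $x_1=\rho$.
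In any case $\nabla H$ is bounded and monotone, so $\chi^{-1}=d\Psi$ converges.
Hence $\chi$ converges to an invertible matrix.

The moments $M_1,M_2$ are explicit functions of $\theta$, $N_1$ and $\widehat y_{11}$.
By \eqref{eq:ab} and $\nu^2=\sum U_k\partial_\alpha Z_k\neq0$, the point $\bw$ is locally an analytic function of $(\theta,\pi,\chi)$, and so of $(\pi,H,\nabla H)$.
Thus $q(x)$ has a limit $q_1$, and $\partial\bw/\partial\theta=O(1+\|\nabla^2H\|)$.
Conversely, \eqref{sys:map} and $d\theta=\chi^{-1}d\pi$ show that $H$ and $\nabla H$ extend to analytic functions on $\cM$ near $q_1$.
Since $\partial\bw/\partial\theta=-A^{-1}\Xi_{\bw\theta}$ and $\Xi_{\bw\theta}$ is surjective, we get $1+\Lambda\asymp1+\|\nabla^2H\|$.

If $x_1<\rho$, then $\nabla^2H$ is bounded.
So $q_1\in\cM^\circ$ and the path continues, a contradiction.
Hence $x_1=\rho$.
If $q_1\in\cM^\circ$, then $\pi$ is locally invertible and $H$ extends analytically to $\bp(\rho)$.
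By Lemma \ref{lem:system} and the implicit function theorem, $\bu$ is then analytic at $\rho$, contrary to Pringsheim's theorem.
\end{proof}

\begin{lemma}\label{lem:root}
We have $\Lambda\asymp(\rho-x)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\phi(\bp)$ be the sum of all first partial derivatives of all the $H_{ab}$.
It has non-negative coefficients, and $|\nabla\phi|\asymp\Lambda$.
Its Hessian in the variables $\log p_i$ is positive semidefinite, and hence so is
\[
\cB=\nabla^2\phi+\operatorname{diag}(\partial_i\phi/p_i).
\]
We claim that $\|\cB\|\asymp\Lambda^3$.

Extend $\phi$ from $\cM$ to an analytic function of $(\bw,\theta)$ near $q_1$, and put $\ba=A^{-1}\nabla_\bw\phi$.
On $\cM^\circ$ we have $\partial\phi/\partial\theta=-\ba\cdot\Xi_{\bw\theta}+O(1)$, so $|\ba|\asymp\Lambda$.
Let $\zeta,\zeta'$ be bounded tangent vectors to $\cM$ at $q(x)$.
Differentiating $\nabla_\bw\Xi=0$ twice and using $d\pi=\chi\,d\theta$, we obtain
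\begin{equation}\label{eq:B}
\cB(d\pi\,\zeta,d\pi\,\zeta')=-\ba\cdot d^2(\nabla_\bw\Xi)(\zeta,\zeta')+O\big(1+\Lambda\,|d\theta\,\zeta|\big).
\end{equation}
This is $O(\Lambda)$.
A unit vector has a preimage of norm $O(\Lambda)$ under $d\pi$, so $\|\cB\|=O(\Lambda^3)$.

For the lower bound, take any sequence $x\to\rho$ along which $\ba/|\ba|$ has a limit $k$.
Since $A\ba=O(1)$, we have $k\in\ker A(q_1)$.
For the same reason we can choose $\zeta$ with $\bw$-component $\ba/|\ba|$ and $\theta$-component $O(1/\Lambda)$.
By Lemma \ref{lem:manifold}(b), choose $\zeta'$ converging to a tangent vector at $q_1$ along which $A(k,k)$ has non-zero derivative.
Then \eqref{eq:B} gives $|\cB(d\pi\,\zeta,d\pi\,\zeta')|\asymp\Lambda$ and $\cB(d\pi\,\zeta',d\pi\,\zeta')=O(\Lambda)$.
By the Cauchy--Schwarz inequality, $\cB(d\pi\,\zeta,d\pi\,\zeta)$ is at least a constant times $\Lambda$.
As $d\pi\,\zeta=O(1/\Lambda)$, the claim follows.

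Now let $\varphi(x)=\phi(\bp(x))$.
The entries of $\bp'$ are bounded above and below, $\bp''=O(\Lambda)$, and all derivatives of $\phi$ are non-negative.
Hence $\varphi'\asymp\Lambda$ and $\varphi''\asymp\Lambda^3$.
So $(\varphi')^{-2}$ tends to zero and $-\big((\varphi')^{-2}\big)'\asymp1$, which gives $(\varphi')^{-2}\asymp\rho-x$.
\end{proof}

\paragraph{Proof of Theorem \ref{thm:main}.}
Consider the equations $\nabla_\bw\Xi=0$, $\pi=(1,\bp)$ and $\bu=\bff(x,\bu)$, with $H$ expressed in terms of $\pi$ and $\theta$ by \eqref{sys:map}.
They form a square system in $(\bw,\theta,\bu)$, rational over $\mathbb Q$ and analytic at $(x,q,\bu)=(\rho,q_1,\bu(\rho))$.
For $0<x<\rho$ its Jacobian is invertible, because $A$, $\chi$ and $I-\bff_\bu$ are.
Hence $\bu$ and $C^\bullet$ are algebraic.

Near $\rho$ the solution lies on a one-dimensional component of the analytic set defined by the system.
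So $C^\bullet$ is a convergent series in a fractional power of $\rho-x$.
By Lemmas \ref{lem:system}, \ref{lem:critical} and \ref{lem:root}, its second derivative has order $(\rho-x)^{-1/2}$.
Therefore, in a slit neighbourhood of $\rho$,
\begin{equation}\label{eq:puiseux}
C^\bullet(x)=C_0-C_2\Big(1-\frac x\rho\Big)+C_3\Big(1-\frac x\rho\Big)^{3/2}(1+o(1)),\qquad C_3>0 .
\end{equation}
If all degrees are odd, then $C^\bullet$ is even and has the same expansion at $-\rho$.

At any other point of $|x|=\rho$ we have $|y_{ab}(x)|<y_{ab}(\rho)$ and $|v_j(x)|\le v_j(\rho)$.
A core has more edges than vertices, so $H$ is analytic at $\bp(x)$.
The matrix $\bff_\bu$ is bounded in modulus by its value at $\rho$, so it has spectral radius less than one.
Hence $\bu$ and $C^\bullet$ are analytic at $x$.

The transfer theorem \cite[Chapter VI]{FS09} turns \eqref{eq:puiseux} into
\[
[x^n]C^\bullet\sim\frac{3C_3}{4\sqrt\pi}\,n^{-5/2}\rho^{-n},
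\]
with an extra factor 2 if all degrees are odd.
Dividing by $n$ proves (a), with $\gamma=1/\rho$.
After integration, the first non-integer exponent in the expansion of $C$ is $5/2$.
The same holds for $\exp(C)$, with the coefficient multiplied by $e^{C(\rho)}$, and this proves (b). \qed

\paragraph{Proof of Theorem \ref{thm:unl}.}
The argument above uses only the following facts about graphs: Lemmas \ref{lem:compare}--\ref{lem:system}, Lemma \ref{lem:positive}(b), and the form of the system.
The latter means that $\bff$ and $C^\bullet$ are series in $x,\bu$ with non-negative coefficients which, apart from the term $\frac12H$, converge in a neighbourhood of $(\rho,\bu(\rho))$.
We verify these facts for unlabelled graphs, using P\'olya theory for networks \cite{W82,CFKS08} and cycle pointing \cite{BFKV11}.
As in \cite{S26}, we do not need to classify the symmetries of the cores.

\smallskip\noindent\emph{The equations.}
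We now count pairs formed by a labelled structure and an automorphism $\sigma$ fixing its root or poles.
The pair has weight $\xi^ix^j/(i+j)!$ if $\sigma$ fixes $i$ labelled vertices and moves $j$.
At $\xi=x$ these series are the ordinary generating functions of unlabelled structures, and $\xi\partial_\xi$ counts those with a marked vertex.
We add to $\bu$ the series $\bar y_a$, which count automorphisms exchanging the poles of a network with pole degrees $a,a$.

Suppose a structure is obtained from a \emph{frame} by substitution at its edges and vertices.
Then $\sigma$ induces an automorphism of the frame.
A fixed vertex or edge contributes the corresponding series in $\xi,x$, barred if the edge is reversed.
An orbit of length $k\ge2$ contributes the ordinary generating function at $x^k$, barred if $\sigma^k$ reverses the edge.
We treat the latter as known functions of $x$.

The equations change as follows.
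In \eqref{eq:v} the factor $x$ becomes $\xi$.
The exponent of $E$ gains the usual terms for parallel components permuted cyclically, and $T$ gains a sum over cores with a non-trivial automorphism.
A network reversed by $\sigma$ is an edge, a core with a non-trivial automorphism, a parallel composition, or a series composition.
In the last case its two end factors are exchanged, and between them lies a vertex or a reversed network.
This gives equations for the $\bar y_a$.

For $C^\bullet$ we mark a vertex $p$.
If $\sigma$ fixes $p$, we get $v_0$.
Otherwise take the fixed node of the block tree nearest to $p$.
If it is a cut vertex, it is our frame, and $p$ lies in a branch that is moved.
If it is a block, then $p$ belongs to the graph attached at a moved vertex $p'$ of this block.
Choose one of the $j$ edges of the block at $p'$, with weight $1/j$.
If the block is a single edge, it is the frame.
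If not, consider its tree of polygons, bonds and 3-connected components \cite{T66}, inserting a bond with two edges between any two adjacent nodes that are not bonds.
This tree has a fixed node, and the frame is the fixed node nearest to the chosen edge.
That edge lies in a moved edge of the frame, or is itself a reversed edge of the frame.
These conditions identify the frame uniquely.

For $rD'(r)$ we mark an edge at the root.
We get $D\langle rsE\rangle$ if it is fixed, and find a frame containing the root in the same way if it is moved.

So the system is \eqref{sys:graph} with additional non-negative terms.
Apart from finitely many, these come from polygons and 3-connected frames with a non-trivial automorphism.

\smallskip\noindent\emph{Convergence.}
The proof of Lemma \ref{lem:compare} uses only lower bounds, so it still applies, also with powers of $\xi$ in the relation $\succeq$.
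We have $\bar y_a\le y_{aa}$.
Since $y$ has infinitely many positive integer coefficients and $y(\rho)<\infty$, we get $\rho<1$.
A series $f$ with non-negative integer coefficients satisfies $f(x^k)\le f(x^2)^{k/2}$ for $k\geq2$, and $f(x^2)\le f(x)^2$.
The last inequality is strict for $f=y_{ab}$, which has at least two terms.

A non-trivial automorphism of a 3-connected planar graph with $m$ edges preserves at most two edges at each vertex.
So it moves at least $m/3$ edges.
At $\xi=x=\rho$, its weight is thus at most $(1-\varepsilon)^m$ times the weight of the identity, for a fixed $\varepsilon>0$.
There are at most $4m$ automorphisms.
The mark costs a factor $O(m)$, since $x^kf'(x^k)=O(f(x^k))$ uniformly for $k\ge2$.
The weights of the identity have a finite sum, because $H\le2T$.
So these terms still converge when all the arguments are slightly increased.
For polygons, the weights of the identity already decay exponentially in $m$, because $Y=\sum_m(QJ)^mQ$ converges at $\rho$.
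The system therefore has the required form.

\smallskip\noindent\emph{The lemmas.}
Now $\frac12H\le T\le H$ and $Q_{22}=S_{11}+\frac12\big(S_{11}^2+S_{11}(x^2)\big)+T_{22}$, while $L_{22}=(1+S_{11})^2+H_{22}$.
This gives Lemma \ref{lem:ineq}(a), and the proofs of (b) and (c) are unchanged.

The proof of Lemma \ref{lem:positive}(b) bounds the series of unlabelled networks with a marked edge.
Twice this series bounds $\xi\partial_\xi y$ at $\xi=x$.
So it suffices to prove the conclusions of Lemma \ref{lem:system} when $\partial_\xi y$ is bounded.
In that case $\partial_\xi\bu$ is bounded, since $\partial_\xi\bar y_a\le\partial_\xi y_{aa}$.
Its entries are positive.
For $\bar y_a$, this is because the three solids in Lemma \ref{lem:compare} have a reflection reversing an edge and fixing a vertex.
As before, $\nabla H$ is bounded, and $\partial_\xi\bu=\sum_k\bff_\bu^k\bff_\xi$ shows that the spectral radius at $\rho$ is less than one.
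Then $\bu'=(I-\bff_\bu)^{-1}(\bff_\xi+\bff_x)$ is bounded, and the rest of Lemma \ref{lem:system} follows.

\smallskip
The proof of Theorem \ref{thm:main}, except for algebraicity, now applies to $C(x)=\sum\tilde c_nx^n$ and gives the estimate for $\tilde c_n$ with $\tilde\gamma=1/\rho$.
Finally $\sum\tilde g_nx^n=\exp\big(\sum_{k\ge1}C(x^k)/k\big)$.
The terms with $k\ge2$ have an analytic sum for $|x|<\sqrt\rho$, and the estimate for $\tilde g_n$ follows. \qed

\end{document}
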